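\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\dl}{\delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\Widim}{\mathrm{Widim}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cone}{\operatorname{cone}}

\title[On the radius of comparison of crossed products]{On the radius of comparison of crossed products by (possibly) nonabelian amenable groups}
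\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the conjecture of Phillips and Toms that the radius of comparison of a crossed product is half the mean dimension of the action.
From an action of a countably infinite amenable group with the uniform Rokhlin property, we first construct minimal homeomorphisms which lose arbitrarily little mean dimension and whose crossed products have no larger radius of comparison.
Combining this with the recently announced integer case of the conjecture, we obtain the conjectured lower bound for every such action.
Finally, we deduce the conjecture for all free minimal actions with the uniform Rokhlin property and Cuntz comparison of open sets, and show that $\mathcal{Z}$-stability is equivalent to the small boundary property for these actions.
\end{abstract}

\maketitle

\section{Introduction}

Since Giol and Kerr found minimal homeomorphisms whose crossed products fail strict comparison \cite{GiolKerr}, mean dimension has been expected to measure exactly how far the rank of a positive operator in a crossed product is from determining its position in the Cuntz order.
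The precise form of this expectation is a conjecture of Phillips and Toms (see \cite{HirshbergPhillips}): for a free minimal action of a countably infinite amenable group $G$ on a compact metrizable space $X$,
\begin{equation}
\label{PT}
\rc(C(X) \rtimes G) = \tfrac12\, \mdim(X,G).
\end{equation}
A companion conjecture asserts that $C(X) \rtimes G$ is $\mathcal{Z}$-stable if and only if the action has the small boundary property; it is one of the two conjectures around which the survey \cite{Gardella} is organized.

The two inequalities in \eqref{PT} have had different histories.
Niu proved the upper bound on the radius of comparison for actions with the uniform Rokhlin property (URP) and Cuntz comparison of open sets (COS) \cite{Niu:URP}, and these hypotheses have since been verified in many cases \cite{Niu:Zd,Naryshkin,GlasnerLiu}.
For the lower bound, the general result has been that of Hirshberg and Phillips \cite{HirshbergPhillips}, in which mean dimension is replaced by a cohomological invariant that is not known to agree with it.
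A preprint of OpenAI from September 2026 proves \eqref{PT} for $G=\Z$ \cite{OpenAI}.
Here we show that the lower bound for $\Z$ implies the lower bound for every action of a countably infinite amenable group with the URP, with no loss in the constant.
It follows that \eqref{PT} holds under exactly the hypotheses of Niu's upper bound.
This includes all free minimal actions of $\Z^d$ and, for an arbitrary countably infinite amenable group, all minimal extensions of free actions on finite-dimensional spaces.
It also follows that, for free minimal actions with the URP, $\mathcal{Z}$-stability forces the small boundary property.

Parts of the method resemble the treatment of ranks by Tikuisis and Toms \cite{TikuisisToms}.
They control a numerical invariant of a limit algebra, the radius of divisibility, by pulling strict inequalities between traces back to a finite stage \cite[Lemma 5.2 and Proposition 5.3]{TikuisisToms}, and they assemble local solutions by direct sums, at the price of errors of small rank \cite[Proposition 4.3]{TikuisisToms}.
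We take similar steps for the radius of comparison, with the difference that a problem at a finite stage of one algebra is solved inside another.
We lay the Rokhlin towers of $(X,G)$ out along a line, obtaining a minimal homeomorphism $(Y,T)$ of Toeplitz type, in the manner of the examples in \cite{LindenstraussWeiss,GiolKerr}.
A comparison problem in $C(Y)\rtimes\Z$ is moved to a finite stage, solved in $C(X)\rtimes G$, and moved back.
The main obstacle is that the bases of the towers are not clopen, so that small towers appear and disappear inside a large one as its base point moves.
Cutting $X$ along the offending boundaries would give up control of the mean dimension.
We instead let the small towers fade in and out of their places on the line continuously, in such a way that few are in transit at any time.
The resulting errors are diagonal, and diagonal elements of small rank are dominated by trivial projections of small rank, whatever the dimension of the base.

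Two limitations should be noted.
First, we use the theorem of \cite{OpenAI} and do not reprove it.
It enters only in the last section, and our reduction to the integers (Theorem \ref{Reduction}) is independent of it.
Second, we do not decide whether every free minimal action of an amenable group has the URP and COS, and so we do not obtain \eqref{PT} without these hypotheses.

The paper is arranged as follows.
Section \ref{PrelimSect} fixes notation, and Section \ref{DiagSect} contains two lemmas on diagonal elements.
In Section \ref{CastleSect} we put the URP into a convenient form, which is used in Section \ref{ModelSect} to construct $(Y,T)$.
The mean dimension of this system is estimated in Section \ref{MdimSect}, and its radius of comparison in Section \ref{RCSect}.
The main theorem and its consequences are in Section \ref{MainSect}.

\section{Preliminaries}
\label{PrelimSect}

Let $D$ be a unital $\mathrm{C}^*$-algebra.
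For $a,b \in \M_\infty(D)_+$ we write $a \precsim b$ if $v_n^*bv_n \to a$ for some sequence $(v_n)$ in $\M_\infty(D)$, and $[a]$ for the Cuntz class of $a$.
The unit of $\M_\nu(D)$ is denoted $1_\nu$.
If $h$ is self-adjoint and $h \leq c$ with $c \geq 0$, then $h_+^2 \leq h_+^{1/2}ch_+^{1/2}$, so that $h_+ \precsim c$.
We shall mostly use this in the form
\begin{equation}
\label{Basic}
h \leq v^*cv + e, \quad c,e \geq 0 \qquad \Longrightarrow \qquad h_+ \precsim c \oplus e.
\end{equation}
If $D$ has stable rank one and $p \in \M_\infty(D)$ is a projection, then $a \oplus p \precsim b \oplus p$ implies $a \precsim b$ \cite[Proposition 4.2]{RordamWinter}.

Write $\mathrm{T}(D)$ for the tracial states of $D$, extended to matrices without normalization, and put $d_\tau(a) = \lim_n \tau(a^{1/n})$.
The algebra $D$ has \emph{$r$-comparison} if $a \precsim b$ whenever $a,b \in \M_\infty(D)_+$ satisfy $d_\tau(a) + r < d_\tau(b)$ for all $\tau \in \mathrm{T}(D)$.
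The \emph{radius of comparison} $\rc(D) \in [0,\infty]$ is the infimum of the $r>0$ for which this holds \cite{Toms}.
All of our algebras are nuclear, so there is no need to consider quasitraces \cite{Haagerup}.

Throughout, $G$ is a countably infinite discrete amenable group acting on a nonempty compact metric space $(X,d)$, and $M_G(X)$ is the set of invariant Borel probability measures.
We put $A = C(X) \rtimes G$, with canonical unitaries satisfying $u_gfu_g^* = f \circ g^{-1}$.
A nonempty finite set $F \subseteq G$ is \emph{$(K,\dl)$-invariant} if $|KF \setminus F| \leq \dl|F|$.
A statement holds for \emph{sufficiently invariant} $F$ if, for some finite $K$ and some $\dl>0$, it holds for all $(K,\dl)$-invariant $F$.
We use two standard facts.
\begin{enumerate}
\item[(F1)] Given $K$ and $\dl$, there is $m \in \N$ such that every sufficiently invariant $F$ contains pairwise disjoint $(K,\dl)$-invariant sets, each with at most $m$ elements, which cover all but $\dl|F|$ elements of $F$. This follows from the quasitiling theorem of \cite{OrnsteinWeiss}.
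\item[(F2)] If $R \subseteq X$ is closed and $\mu(R)<\e$ for all $\mu \in M_G(X)$, then $|\{g \in F: gx \in R\}| < \e|F|$ for all sufficiently invariant $F$ and all $x \in X$. Otherwise, a limit of empirical measures would give $R$ measure at least $\e$.
\end{enumerate}

The following two properties were introduced in \cite{Niu:URP}.
The action has the \emph{URP} if, for all finite $K$ and $\e>0$, there are finitely many open sets $V_i \subseteq X$ and $(K,\e)$-invariant sets $F_i \subseteq G$ such that the sets $sV_i$ ($s \in F_i$) are pairwise disjoint, and the complement of their union has measure less than $\e$ for every $\mu \in M_G(X)$.
It has \emph{COS} if there are $\lambda \in (0,1]$ and $m \in \N$ such that $f \precsim f' \otimes 1_m$ in $A$ whenever $f,f' \in C(X)_+$ satisfy $\mu(\{f>0\}) < \lambda\mu(\{f'>0\})$ for all $\mu \in M_G(X)$.

Let $\rho$ be a continuous pseudometric on a compact metrizable space $Z$.
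An \emph{$\eta$-embedding} of $(Z,\rho)$ is a continuous map $\Phi$ into a finite polyhedron such that $\Phi(z)=\Phi(z')$ implies $\rho(z,z')<\eta$.
The least dimension of such a polyhedron is $\Widim_\eta(Z,\rho)$.
With $d_F(x,x') = \max_{g \in F} d(gx,gx')$, we put
\[ \mdim_\eta(X,G) = \lim_F \frac{\Widim_\eta(X,d_F)}{|F|}, \qquad \mdim(X,G) = \sup_{\eta>0} \mdim_\eta(X,G), \]
the limit being taken as $F$ becomes more and more invariant.
This is the mean dimension of \cite{Gromov,LindenstraussWeiss}.

Finally, $\cone(Z)$ is the space obtained from $Z \times [0,1]$ by collapsing $Z \times \{0\}$ to a point, the \emph{apex}, and its points are written $[z,t]$.
If $t$ is a continuous $[0,1]$-valued function on some space, and $\Phi$ is a continuous $Z$-valued map defined on $\{t>0\}$, then $[\Phi,t]$ is a continuous map into $\cone(Z)$, its value on $\{t=0\}$ being the apex.
If $P_1,\dots,P_k$ are finite polyhedra and $\xi \geq 0$, then the points of $\prod_i \cone(P_i)$ for which
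\begin{equation}
\label{ConeCount}
\sum \{\dim P_i + 1 : \text{the $i$th coordinate is not the apex}\} \leq \xi
\end{equation}
form a polyhedron of dimension at most $\xi$.

\section{Diagonal elements of small rank}
\label{DiagSect}

A positive element of small rank in $\M_k(C(Z))$ need not be dominated by a trivial projection of small rank.
For diagonal elements there is no such obstruction, by a familiar general position argument.
In this section $Z$ is any compact Hausdorff space.

\begin{lemma}
\label{Vandermonde}
Let $e_1,\dots,e_p \in \M_k(C(Z))_+$, and suppose that at most $j$ of them are nonzero at any one point, where $j$ is a nonnegative integer.
Then $e_1 \oplus \cdots \oplus e_p \precsim 1_{jk}$.
\end{lemma}

\begin{proof}
We may assume that $1 \leq j \leq p$.
Take a scalar $j \times p$ matrix, such as a Vandermonde matrix, in which any $j$ columns are linearly independent, and let $v$ be its tensor product with $1_k$.
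There is $c>0$ such that $\|v\zeta\|^2 \geq c\|\zeta\|^2$ for every $\zeta \in (\mathbb{C}^k)^p$ with at most $j$ nonzero components.
With $e = \bigoplus_i e_i$, this gives $ce \leq e^{1/2}v^*ve^{1/2}$.
The right-hand side is Cuntz equivalent to $vev^*$, which lies in $\M_{jk}(C(Z))$.
\end{proof}

Let us call an array $(t_{i,j})$ of numbers in $[0,1]$ a \emph{matching} if each row and each column has at most one nonzero entry.
An index $i$ is \emph{matched} if $t_{i,j}=1$ for some $j$, and likewise for an index $j$.

\begin{lemma}
\label{Matching}
Let $(a_i)_{i \in I}$ and $(b_j)_{j \in J}$ be finite families in $\M_k(C(Z))_+$, let $t_{i,j}:Z \to [0,1]$ be continuous, and let $\xi \geq 0$.
Suppose that, for every $z \in Z$,
\begin{enumerate}
\item[(i)] $(t_{i,j}(z))$ is a matching;
\item[(ii)] $a_i(z) = b_j(z)$ whenever $t_{i,j}(z)=1$;
\item[(iii)] at most $\xi$ indices $i$ with $a_i(z) \neq 0$ are unmatched at $z$.
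\end{enumerate}
Then $\bigoplus_i a_i \precsim \big(\bigoplus_j b_j\big) \oplus 1_{\lfloor \xi \rfloor k}$.
\end{lemma}

\begin{proof}
Let $v$ be the $J \times I$ block matrix with entries $t_{i,j}1_k$.
By (i),
\[ v^*\Big(\bigoplus_j b_j\Big)v = \bigoplus_i \sum_j t_{i,j}^2b_j. \]
Put $e_i = (a_i - \sum_j t_{i,j}^2b_j)_+$.
This vanishes wherever $a_i$ vanishes, and also wherever $i$ is matched.
Since $\bigoplus_i a_i \leq v^*(\bigoplus_j b_j)v + \bigoplus_i e_i$, the result follows from \eqref{Basic} and Lemma \ref{Vandermonde}.
\end{proof}

\section{Castles of constant height}
\label{CastleSect}

\begin{defn}
A \textbf{castle} of height $N$ and tolerance $\e$ consists of a compact set $X_0 \subseteq X$, a locally constant assignment of an $N$-element set $S(x) \subseteq G$ containing the identity to each $x \in X_0$, and a continuous function $\theta:X \to [0,1]$ vanishing off $X_0$, such that
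\begin{enumerate}
\item[(i)] the map $(x,s) \mapsto sx$ is injective on $\{(x,s): x \in X_0,\ s \in S(x)\}$;
\item[(ii)] there is a closed set $R \subseteq X$, with $\mu(R)<\e$ for all $\mu \in M_G(X)$, such that every point outside $R$ has the form $sx$ with $\theta(x)=1$ and $s \in S(x)$.
\end{enumerate}
The finitely many sets $S(x)$ are the \textbf{shapes} of the castle.
\end{defn}

\begin{prop}
\label{ConstantHeight}
Suppose that the action has the URP, and let a finite set $K \subseteq G$ and $\e \in (0,1)$ be given.
For every sufficiently large $N$, there is a castle of height $N$ and tolerance $\e$ whose shapes are $(K,\e)$-invariant.
\end{prop}

\begin{proof}
Choose $\dl>0$ with $(3+2|K|)\dl<\e$, let $m$ be given by (F1), and let $N \geq m/\dl$.
Apply the URP to get towers $(V_i,F_i)$ whose union has measure greater than $1-\dl$ for every invariant measure, with each $F_i$ so invariant that (F1) applies to it and $|F_i| \geq N/\dl$.
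The last requirement can be met because $G$ is infinite.

Write down the elements of the subsets of $F_i$ given by (F1), one subset after another.
Cut this list into consecutive pieces of length $N$, discarding fewer than $N$ elements at the end.
Each piece $S$ is a union of disjoint $(K,\dl)$-invariant sets and at most $2m$ further elements, so
\[ |KS \setminus S| \leq \dl N + 2m|K| \leq \e N. \]
The pieces cover at least $(1-2\dl)|F_i|$ elements of $F_i$.
For each piece $S$ choose $s \in S$, and form the tower with base $sV_i$ and shape $Ss^{-1}$.
We obtain towers $(U_j,S_j)$ with pairwise disjoint open levels, whose shapes are $(K,\e)$-invariant, have $N$ elements and contain the identity.
Their union has measure greater than $1-3\dl > 1-\e$ for every invariant measure.

Write $U_j$ as an increasing union of open sets $U_{j,k}$ with closures in $U_j$, and put $R_k = X \setminus \bigcup_j S_jU_{j,k}$.
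The sets $\{\mu \in M_G(X): \mu(R_k) \geq \e\}$ are compact and decrease to the empty set, so one of them is empty.
For this $k$, take $\theta$ equal to $1$ on $\bigcup_j U_{j,k}$, with support $X_0$ contained in the disjoint union $\bigcup_j U_j$.
Set $S(x)=S_j$ for $x \in X_0 \cap U_j$, and $R=R_k$.
\end{proof}

\begin{lemma}
\label{Counting}
Consider a castle as above, and let $\Sigma$ be the union of its shapes.
For a finite set $F \subseteq G$, put $F^\circ = \{g \in G: \Sigma g \subseteq F\} \subseteq F$.
\begin{enumerate}
\item[(i)] For $x \in X$, the sets $S(gx)g$, where $g$ runs over the elements with $gx \in X_0$, are pairwise disjoint. Hence at most $|\Sigma F|/N$ such $g$ lie in $F$, and at most $|F|/N$ lie in $F^\circ$.
\item[(ii)] If $F$ is sufficiently invariant then, for every $x \in X$, at least $(1-2\e)|F|/N$ elements $g \in F^\circ$ satisfy $\theta(gx)=1$.
\item[(iii)] $\mu(\{\theta=1\}) \geq (1-\e)/N$ for every $\mu \in M_G(X)$.
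\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $sg=s'g'$ with $s \in S(gx)$ and $s' \in S(g'x)$, then $s(gx)=s'(g'x)$, so $s=s'$ and $g=g'$.

(ii) By (F2), if $F$ is sufficiently invariant then at least $(1-2\e)|F|$ elements $h \in F$ satisfy both $hx \notin R$ and $\Sigma\Sigma^{-1}h \subseteq F$.
For such $h$, write $hx=sx'$ with $\theta(x')=1$ and $s \in S(x')$, and put $g=s^{-1}h$.
Then $g \in F^\circ$, $\theta(gx)=1$ and $h \in S(gx)g$.
Each $g$ accounts for at most $N$ elements $h$.

(iii) We have $1-\e < \mu(X \setminus R) \leq N\mu(\{\theta=1\})$.
\end{proof}

\section{A minimal homeomorphism built from castles}
\label{ModelSect}

We shall place the towers of one castle which lie inside a tower of the next into a fixed row of slots.
The next lemma allows us to do this continuously, while filling almost all of the slots.

\begin{lemma}
\label{Slots}
Let $L,p,q \in \N$ with $q \geq 2$.
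There are continuous functions $t_{\sigma,i}:[0,1]^p \to [0,1]$, for $1 \leq \sigma \leq L$ and $1 \leq i \leq p$, such that for every $\lambda = (\lambda_1,\dots,\lambda_p)$,
\begin{enumerate}
\item[(i)] $(t_{\sigma,i}(\lambda))$ is a matching, and $t_{\sigma,i}(\lambda) \leq \lambda_i$;
\item[(ii)] if at most $L$ of the $\lambda_i$ are nonzero and at least $(1-\gamma)L$ are equal to $1$, where $\gamma \in (0,1)$, then at least $(1-3\gamma-2/q)L-2$ indices $\sigma$ are matched.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c_0=0$ and $c_i = \lambda_1+\cdots+\lambda_i$, let $I_i$ be the open interval $(c_{i-1},c_i)$, and put $z_\sigma = \sigma(1+1/q)$.
Define
\[ t_{\sigma,i}(\lambda) = \lambda_i \min\{1,\ 3q \dist(z_\sigma, \R \setminus I_i)\}. \]
This is continuous in $\lambda$.
The intervals $I_i$ are disjoint, and each contains at most one $z_\sigma$, which proves (i).

In the situation of (ii), we have $(1-\gamma)L \leq c_p \leq L$, so at least $(1-\gamma-1/q)L-1$ of the points $z_\sigma$ lie in $[0,c_p]$.
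This interval is the union of at most $\gamma L$ closed intervals $\overline{I_i}$ with $0<\lambda_i<1$, and at most $\gamma L+1$ disjoint \emph{runs}, that is, maximal unions of adjacent closed intervals $\overline{I_i}$ with $\lambda_i=1$.
Each interval of the first kind contains at most one $z_\sigma$.
If $z_\sigma$ lies in a run with left endpoint $c$, then $\sigma$ is matched unless $\dist(z_\sigma,c+\Z)<1/(3q)$.
Since $z_\sigma \equiv \sigma/q$ modulo $1$, this happens for at most one of any $q$ consecutive values of $\sigma$.
A run containing $l$ of the points $z_\sigma$ therefore contributes at most $l/q+1$ unmatched indices.
In all, at most $\gamma L + L/q + \gamma L + 1$ of the indices with $z_\sigma \in [0,c_p]$ are unmatched.
\end{proof}

From now until the end of Section \ref{RCSect}, we assume that the action has the URP.
Fix numbers $\e_n>0$ such that
\[ \dl_n := 9\sum_{k \geq n} \e_k < 1 \qquad (n \geq 1), \]
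and finite sets $K_1 \subseteq K_2 \subseteq \cdots$ with union $G$.
We construct castles $(X_n,S_n,\theta_n)$ of height $N_n$ and tolerance $\e_n$, where $N_{n+1}=L_nN_n$, together with continuous maps
\[ \pi_{n,\sigma}:C_{n+1} \to C_n \quad (1 \leq \sigma \leq L_n), \qquad \text{where } C_n := \cone(X_n). \]
We write $\Sigma_n$ for the union of the shapes of the $n$th castle, and $\partial C_n$ for the closed subset of $C_n$ consisting of the apex and the points $[x,1]$.
For $m \geq n$, let $W_{m,n}$ be the set of words $w=(\sigma_{m-1},\dots,\sigma_n)$ with $1 \leq \sigma_k \leq L_k$.
Thus $|W_{m,n}|=N_m/N_n$.
We put
\[ \pi_w = \pi_{n,\sigma_n} \circ \cdots \circ \pi_{m-1,\sigma_{m-1}}: C_m \to C_n, \]
the empty word giving the identity map.
Each $C_n$ is given a compatible metric.

The first castle is any castle of tolerance $\e_1$; its height $N_1$ may be taken as large as we wish.
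Suppose that the first $n$ castles and the maps between their cones have been chosen.
Take a finite set $Q_n \subseteq C_n$ such that for every $c \in C_n$ there is $c' \in Q_n$ with
\begin{equation}
\label{Net}
\dist(\pi_w(c),\pi_w(c')) < 1/n \qquad (k \leq n,\ w \in W_{n,k}).
\end{equation}
By Proposition \ref{ConstantHeight}, there is a castle $(X_{n+1},S_{n+1},\theta_{n+1})$ of tolerance $\e_{n+1}$ and height $L_nN_n$, where
\begin{equation}
\label{Lbig}
\e_nL_n \geq 2|Q_n|^2+2,
\end{equation}
whose shapes are $(K_{n+1},1/(n+1))$-invariant and are invariant enough for Lemma \ref{Counting}(ii) to apply with respect to the $n$th castle.

Call the last $2|Q_n|^2$ values of $\sigma \in \{1,\dots,L_n\}$ \emph{reserved}.
For these we let $\pi_{n,\sigma}$ be constant, with values chosen so that every ordered pair of points of $Q_n$ occurs at two consecutive values of $\sigma$.

For each shape $S$ of the new castle, fix an enumeration $g_1,\dots,g_p$ of $\{g: \Sigma_ng \subseteq S\}$.
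For $x \in X_{n+1}$ with $S_{n+1}(x)=S$ and unreserved $\sigma$, put
\[ t_{\sigma,g_i}(x) = t_{\sigma,i}\big(\theta_n(g_1x),\dots,\theta_n(g_px)\big), \]
using Lemma \ref{Slots} with $L=L_n$ and $q=\lceil 1/\e_n \rceil$.
In all other cases put $t_{\sigma,g}(x)=0$.
These are continuous functions on $X_{n+1}$, they form a matching at each point, and $t_{\sigma,g}(x) \leq \theta_n(gx)$.
By Lemma \ref{Counting}, part (ii) of Lemma \ref{Slots} applies with $\gamma=2\e_n$.
Together with \eqref{Lbig}, this shows that at each $x \in X_{n+1}$,
\begin{equation}
\label{Filled}
\text{at least $(1-9\e_n)L_n$ indices $\sigma$ are matched.}
\end{equation}
Let $\psi_\sigma(t) = \min\{1,\max\{0,L_nt-\sigma+1\}\}$.
Then $\psi_\sigma(0)=0$ and $\psi_\sigma(1)=1$, and for each $t$ at most one of the numbers $\psi_\sigma(t)$ lies in $(0,1)$.
For unreserved $\sigma$, define
\[ \pi_{n,\sigma}[x,t] = [gx,\ t_{\sigma,g}(x)\psi_\sigma(t)] \qquad \text{if } t_{\sigma,g}(x)>0, \]
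and let $\pi_{n,\sigma}[x,t]$ be the apex if there is no such $g$.
The second coordinate is the continuous function $\psi_\sigma(t)\sum_g t_{\sigma,g}(x)$, which vanishes for $t=0$, and $g$ is locally constant where this function is positive.
Hence $\pi_{n,\sigma}$ is well defined and continuous.
This completes the construction.

\begin{prop}
\label{Composite}
Let $m>n$.
There are continuous functions $t_{w,g}:X_m \to [0,1]$, for $w \in W_{m,n}$ and $g \in G$, such that for every $x \in X_m$,
\begin{enumerate}
\item[(i)] $(t_{w,g}(x))$ is a matching;
\item[(ii)] if $t_{w,g}(x)>0$, then $gx \in X_n$ and $g \in S_n(gx)g \subseteq S_m(x)$;
\item[(iii)] if $t_{w,g}(x)=1$, then $\theta_n(gx)=1$ and $\pi_w[x,1]=[gx,1]$;
\item[(iv)] at least $(1-\dl_n)N_m/N_n$ words $w$ are matched.
\end{enumerate}
Moreover, for every $k$ and every $c \in C_{k+1}$,
\begin{enumerate}
\item[(v)] at most $10\e_kL_k$ indices $\sigma$ satisfy $\pi_{k,\sigma}(c) \notin \partial C_k$.
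\end{enumerate}
\end{prop}

\begin{proof}
For $m=n+1$ we use the functions already constructed.
For larger $m$, write $w=(\sigma,w')$ with $w' \in W_{m-1,n}$, and define inductively
\[ t_{w,g}(x) = \sum_{h \in G} t_{\sigma,h}(x)\,t_{w',gh^{-1}}(hx). \]
Here a term is taken to be zero if its first factor is zero; otherwise $hx \in X_{m-1}$, and the second factor is defined.
Each term is continuous, and at most one term is nonzero at any point.

Parts (ii) and (iii) follow at once by induction.
For (i), suppose that $t_{w,g}(x)>0$, and let $h$ index the nonzero term.
The word $w$ determines $h$, and then $gh^{-1}$, so it determines $g$.
Conversely, $g \in S_{m-1}(hx)h$, so $g$ determines $h$ by Lemma \ref{Counting}(i).
Then $h$ determines $\sigma$, and $gh^{-1}$ determines $w'$.
Part (iv) follows from \eqref{Filled}, since $\prod_{k=n}^{m-1}(1-9\e_k) \geq 1-\dl_n$.

For (v), write $c=[x,t]$.
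If $\sigma$ is matched at $x$, then $\pi_{k,\sigma}(c)$ has the form $[gx,\psi_\sigma(t)]$, and this lies in $\partial C_k$ for all but at most one such $\sigma$.
By \eqref{Filled} and \eqref{Lbig}, the number of exceptions is at most $9\e_kL_k+1 \leq 10\e_kL_k$.
\end{proof}

We can now define the homeomorphism.
Adjoin an isolated point $*$ to each $C_n$, and put
\[ \Omega = \prod_{n \geq 1} (C_n \sqcup \{*\})^{\Z}. \]
This is a compact metrizable space, whose points we write as $y=(y_n(i))$.
Let $T$ be the shift, $(Ty)_n(i)=y_n(i+1)$.
Let $Y^{(m)}$ be the set of $y \in \Omega$ such that
\begin{enumerate}
\item[(a)] for $n \leq m$, the set $\{i: y_n(i) \neq *\}$ is a coset of $N_n\Z$;
\item[(b)] for $n<m$, if $y_{n+1}(i) \neq *$ then
\[ y_n(i+(\sigma-1)N_n) = \pi_{n,\sigma}(y_{n+1}(i)) \qquad (1 \leq \sigma \leq L_n). \]
\end{enumerate}
These sets are closed, invariant and decreasing, and we put $Y=\bigcap_m Y^{(m)}$.

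For $c \in C_m$, let $j_m(c)$ be the unique point $y \in Y^{(m)}$ with $y_m(i)=c$ for $i \in N_m\Z$, and $y_n \equiv *$ for $n>m$.
It has period $N_m$, and depends continuously on $c$.
In particular each $Y^{(m)}$ is nonempty, and hence so is $Y$.
If $y \in Y$ and $y_m(i)=c \neq *$, we call $[i,i+N_m)$ an \emph{$m$-block} of $y$ with \emph{label} $c$.
On this interval, $y_1,\dots,y_m$ agree with the corresponding coordinates of $T^{-i}j_m(c)$.

\begin{prop}
\label{Minimal}
The system $(Y,T)$ is minimal and has an infinite odometer as a factor.
The algebra $B = C(Y) \rtimes \Z$ has stable rank one.
\end{prop}

\begin{proof}
Let $y,y' \in Y$ and $n \in \N$, and take any $m \geq n$ with $N_m>2n$.
The interval $[-n,n]$ is covered by two consecutive $m$-blocks of $y$, with labels $c_1,c_2$, say.
Choose $c_1',c_2' \in Q_m$ approximating these as in \eqref{Net}.
Because of the reserved slots, $y'$ has two consecutive $m$-blocks with labels $c_1',c_2'$.
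Translate $y'$ so that they occupy the same positions as the two blocks of $y$.
For $k \leq n$ and $|i| \leq n$, the entries $y_k(i)$ and $y'_k(i)$ are now either both $*$ or within $1/m$ of each other.
Hence $y$ is in the orbit closure of $y'$, which proves minimality.

The cosets in (a) give a factor map onto the odometer $\varprojlim \Z/N_n\Z$, which is a Cantor set.
The last assertion now follows from \cite{ArcheyPhillips}, where it is shown that the crossed product by a minimal homeomorphism of a compact metric space has stable rank one if the space maps continuously onto the Cantor set.
\end{proof}

\section{The mean dimension of the model}
\label{MdimSect}

\begin{prop}
\label{MdimModel}
Let $\eta>0$, and put $D=\Widim_\eta(X,d)$.
Then
\[ \mdim_\eta(X,G) \leq \mdim(Y,T) + \frac1{N_1} + (D+1)\dl_1. \]
\end{prop}

\begin{proof}
We may assume that $\mdim(Y,T)$ is finite, and we fix $\xi>\mdim(Y,T)$.
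Let $\rho$ be a compatible metric on $C_1 \sqcup \{*\}$, and choose $\eta'>0$ such that, for $x,x' \in X_1$,
\begin{equation}
\label{Modulus}
\rho([x,1],[x',1])<\eta' \quad \Longrightarrow \quad d(sx,sx')<\eta \text{ for all } s \in \Sigma_1.
\end{equation}
Define pseudometrics on $\Omega$ by $\rho_N(y,y') = \max_{0 \leq i<N} \rho(y_1(i),y_1'(i))$.

Since $\rho_1$ is continuous and $\mdim(Y,T)<\xi$, there are $N$ and an $\eta'$-embedding $\Phi$ of $(Y,\rho_N)$ into a polyhedron of dimension less than $\xi N$.
Polyhedra are absolute neighbourhood retracts, so $\Phi$ extends to a closed neighbourhood of $Y$ in $\Omega$.
The pairs $(y,y')$ in this neighbourhood with $\Phi(y)=\Phi(y')$ and $\rho_N(y,y') \geq \eta'$ form a compact set which misses $Y \times Y$.
Hence, for some $n$, the extension is an $\eta'$-embedding of $(Y^{(n)},\rho_N)$.
The sequence $k \mapsto \Widim_{\eta'}(Y^{(n)},\rho_k)$ is subadditive, so
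\[ \Widim_{\eta'}(Y^{(n)},\rho_{N_m}) < \xi N_m \]
for all large $m$.
Fix such an $m>n$.
Composing with $j_m:C_m \to Y^{(n)}$, we obtain a polyhedron $P$ with $\dim P<\xi N_m$ and a continuous map $\Psi:C_m \to P$ such that
\begin{equation}
\label{Psi}
\Psi(c)=\Psi(c') \quad \Longrightarrow \quad \rho(\pi_w(c),\pi_w(c'))<\eta' \text{ for all } w \in W_{m,1}.
\end{equation}

For $w \in W_{m,1}$ and $h \in \Sigma_m$, let $\hat t_{w,h} \in C(X)$ be equal to $\theta_mt_{w,h}$ on $X_m$ and to zero elsewhere.
Consider the closed set
\[ E = \{shx : \hat t_{w,h}(x)=1 \text{ for some } w, \text{ and } s \in S_1(hx)\}. \]
Choose a continuous function $\chi:X \to [0,1]$ whose zero set is $E$, and an $\eta$-embedding $\phi:X \to Q$ with $\dim Q=D$.
Let $F \subseteq G$ be finite, and put $F'=\Sigma_m^{-1}F$.
Let $\Theta$ be the continuous map on $X$ whose coordinates at $x$ are
\begin{enumerate}
\item[(1)] $\big[\Psi[gx,1],\ \theta_m(gx)\big] \in \cone(P)$, for $g \in F'$;
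\item[(2)] $\hat t_{w,h}(gx) \in [0,1]$, for $g \in F'$, $w \in W_{m,1}$ and $h \in \Sigma_m$;
\item[(3)] $[\phi(kx),\chi(kx)] \in \cone(Q)$, for $k \in F$.
\end{enumerate}

We claim that $\Theta$ is an $\eta$-embedding of $(X,d_F)$.
Suppose that $\Theta(x)=\Theta(x')$, and let $k \in F$.
If $kx \notin E$, then (3) gives $\phi(kx)=\phi(kx')$, and so $d(kx,kx')<\eta$.
Otherwise, $kx=shx_0$, where $\hat t_{w,h}(x_0)=1$ and $s \in S_1(hx_0)$.
By Proposition \ref{Composite}(ii) we have $sh \in \Sigma_m$, so $g=(sh)^{-1}k$ lies in $F'$, and $gx=x_0$.
By (2), $\hat t_{w,h}(gx')=1$ as well.
Thus $\theta_m(gx)=\theta_m(gx')=1$, and (1) gives $\Psi[gx,1]=\Psi[gx',1]$.
From \eqref{Psi} and Proposition \ref{Composite}(iii) we get $\rho([hgx,1],[hgx',1])<\eta'$.
Since $k=shg$, \eqref{Modulus} gives $d(kx,kx')<\eta$, and the claim is proved.

It remains to bound the sum in \eqref{ConeCount} at $\Theta(x)$, where $[0,1]$ is regarded as the cone over a point.
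By Lemma \ref{Counting}(i), at most $|\Sigma_m\Sigma_m^{-1}F|/N_m$ elements $g \in F'$ have $gx \in X_m$.
Each of these contributes at most $\xi N_m+1$ through (1), and at most $N_m/N_1$ through (2).
The other elements of $F'$ contribute nothing.

For (3), let $F$ be sufficiently invariant.
By Lemma \ref{Counting}, $F$ contains at least $(1-2\e_m)|F|/N_m$ disjoint sets $S_m(gx)g$ with $\theta_m(gx)=1$.
By Proposition \ref{Composite}, each of them contains at least $(1-\dl_1)N_m/N_1$ sets $S_1(hgx)hg$ with $\hat t_{w,h}(gx)=1$ for some $w$, and these are disjoint by Lemma \ref{Counting}(i).
Every element $k$ of one of these sets satisfies $kx \in E$.
So at most $(2\e_m+\dl_1)|F|$ coordinates in (3) differ from the apex.

Dividing by $|F|$ and letting $F$ become more and more invariant, we find that
\[ \mdim_\eta(X,G) \leq \xi + \frac1{N_m} + \frac1{N_1} + (D+1)(2\e_m+\dl_1). \]
Now let $m \to \infty$, and then let $\xi$ decrease to $\mdim(Y,T)$.
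\end{proof}

\section{The radius of comparison of the model}
\label{RCSect}

We first describe the finite stages of $B=C(Y) \rtimes \Z$, which are the usual subalgebras attached to clopen towers (compare \cite{Putnam}).
Let $u \in B$ be the unitary with $ufu^*=f \circ T^{-1}$, and let $Y_n=\{y \in Y: y_n(0) \neq *\}$.
The clopen sets $T^iY_n$, for $0 \leq i<N_n$, partition $Y$.
For $f \in C(C_n)$, let $\hat f \in C(Y)$ be equal to $f(y_n(0))$ on $Y_n$ and to zero elsewhere.
There is a unital $*$-homomorphism
\[ \iota_n:\M_{N_n}(C(C_n)) \to B, \qquad \iota_n(f \otimes e_{ij}) = u^i\hat fu^{-j} \quad (0 \leq i,j<N_n). \]
By (b), we have $\iota_n = \iota_m \circ \phi_{n,m}$ for $m \geq n$, where
\[ \phi_{n,m}(\alpha) = \bigoplus_{w \in W_{m,n}} \alpha \circ \pi_w, \]
the words being listed in lexicographic order.
We use the same symbols for the matrix amplifications of these maps, and identify $\M_\ell(\M_{N_n}(C(C_n)))$ with $\M_{\ell N_n}(C(C_n))$.
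On Cuntz classes, $\iota_n$ sends a constant projection of rank $\nu$ to $\nu q_n$, where $q_n$ is the class of the characteristic function of $Y_n$.
Note that $q_n=(N_m/N_n)q_m$.

The next lemma plays the role of \cite[Lemma 5.2(ii)]{TikuisisToms}, and is proved by the same kind of compactness argument.

\begin{lemma}
\label{FiniteStage}
Let $h \in \M_{\ell N_n}(C(C_n))$ be self-adjoint, and suppose that $\tau(\iota_n(h))>r$ for all $\tau \in \mathrm{T}(B)$.
Then, for all sufficiently large $m$,
\[ \Tr\big(\phi_{n,m}(h)(c)\big) > rN_m \qquad (c \in C_m). \]
\end{lemma}

\begin{proof}
Define $H \in C(\Omega)$ by $H(y)=\Tr h(y_n(0))$ if $y_n(0) \neq *$, and $H(y)=0$ otherwise.
For $m \geq n$ and $c \in C_m$, let $\mu_c$ be the invariant probability measure on the periodic orbit of $j_m(c)$.
Then
\[ \int H\,d\mu_c = \frac1{N_m}\Tr\big(\phi_{n,m}(h)(c)\big). \]
If the lemma were false, then some sequence of these measures, with $m \to \infty$, would converge to an invariant measure $\mu$ with $\int H\,d\mu \leq r$.
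This measure is supported on every $Y^{(m)}$, and hence on $Y$.
The trace $\tau$ on $B$ which it induces satisfies $\tau(\iota_n(h)) = \int H\,d\mu \leq r$, a contradiction.
\end{proof}

The following proposition is where comparison in $A=C(X) \rtimes G$ is used.

\begin{prop}
\label{Transfer}
Suppose that $A$ has $r_0$-comparison, where $r_0>0$.
Let $\alpha,\beta \in \M_{\ell N_n}(C(C_n))_+$ satisfy
\[ \rank \alpha(c) + r_1N_n \leq \rank \beta(c) \qquad (c \in C_n), \]
where $r_1(1-\e_n)>r_0$.
Then for every $\e>0$ there are $m>n$ and an integer $\nu \leq 5\dl_n\ell N_m$ such that
\[ \phi_{n,m}((\alpha-\e)_+) \precsim \phi_{n,m}(\beta) \oplus 1_\nu \quad \text{in } \M_\infty(C(C_m)). \]
\end{prop}

\begin{proof}
Put $k=\ell N_n$.
Define $a,b \in \M_k(C(X))_+$ by
\[ a(x)=\theta_n(x)\,\alpha[x,1], \qquad b(x)=\theta_n(x)\,\beta[x,1] \qquad (x \in X_n), \]
and by zero off $X_n$.
A trace $\tau \in \mathrm{T}(A)$ restricts on $C(X)$ to some $\mu \in M_G(X)$, and Lemma \ref{Counting}(iii) gives
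\[ d_\tau(b)-d_\tau(a) \geq r_1N_n\,\mu(\{\theta_n>0\}) \geq r_1(1-\e_n) > r_0. \]
Hence $a \precsim b$ in $A$.
We may therefore find a finite set $K \subseteq G$ containing the identity, and $v=\sum_{s \in K}u_sv_s$ with $v_s \in \M_k(C(X))$, such that $a-\e/2 \leq v^*bv$.

For $x \in X$, represent $A$ on $\ell^2(G)$ by letting $f \in C(X)$ act as multiplication by $g \mapsto f(gx)$, and $u_s$ as left translation by $s$.
For a finite set $S \subseteq G$, the operator $v$ maps $\ell^2(S) \otimes \mathbb{C}^k$ into $\ell^2(KS) \otimes \mathbb{C}^k$, by a matrix which depends continuously on $x$.
Compressing the inequality $a-\e/2 \leq v^*bv$ to $\ell^2(S) \otimes \mathbb{C}^k$ and using \eqref{Basic}, we obtain
\begin{equation}
\label{Window}
\bigoplus_{g \in S} (a \circ g-\e/2)_+ \precsim \bigoplus_{g \in KS} b \circ g \qquad \text{in } \M_\infty(C(X)).
\end{equation}

Choose $m>n$ so large that $|\Sigma_nKS| \leq (1+\dl_n)N_m$ for every shape $S$ of the $m$th castle.
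Put $L=N_m/N_n$ and
\[ \alpha'=\phi_{n,m}((\alpha-\e/2)_+), \qquad \beta'=\phi_{n,m}(\beta), \qquad \nu_0=\lfloor 3\dl_nL \rfloor k. \]
We claim that
\begin{equation}
\label{Boundary}
\alpha'|_{\partial C_m} \precsim \beta'|_{\partial C_m} \oplus 1_{\nu_0}.
\end{equation}
The space $\partial C_m$ is a finite disjoint union of clopen sets, namely the apex and the sets $Z_S=\{[x,1]: S_m(x)=S\}$, so these may be treated separately.
At the apex, \eqref{Boundary} holds because $\rank \alpha' \leq \rank \beta'$.

We identify $Z_S$ with a closed subset of $X$, and apply Lemma \ref{Matching} twice, with the functions $t_{w,g}$ of Proposition \ref{Composite}.
If $t_{w,g}(x)=1$, then
\[ \alpha(\pi_w[x,1])=a(gx) \quad \text{and} \quad \beta(\pi_w[x,1])=b(gx). \]
At most $\dl_nL$ words are unmatched at any point, so over $Z_S$ we have
\[ \alpha' \precsim \Big(\bigoplus_{g \in S} (a \circ g-\e/2)_+\Big) \oplus 1_{\lfloor \dl_nL \rfloor k}. \]
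On the other hand, Lemma \ref{Counting}(i) shows that at most $(1+\dl_n)L$ elements $g \in KS$ satisfy $gx \in X_n$, and at least $(1-\dl_n)L$ of these are matched.
Since $b$ vanishes off $X_n$, over $Z_S$ we have
\[ \bigoplus_{g \in KS} b \circ g \precsim \beta' \oplus 1_{\lfloor 2\dl_nL \rfloor k}. \]
These two relations and \eqref{Window} prove \eqref{Boundary}.

By \eqref{Boundary} and the Tietze extension theorem, there is a rectangular matrix $z$ over $C(C_m)$ such that $z^*(\beta' \oplus 1_{\nu_0})z$ is within $\e/2$ of $\alpha'$ on $\partial C_m$.
Then
\[ e := \big(\alpha'-\e/2-z^*(\beta' \oplus 1_{\nu_0})z\big)_+ \in \M_{\ell N_m}(C(C_m)) \]
vanishes on $\partial C_m$, and \eqref{Basic} gives
\[ \phi_{n,m}((\alpha-\e)_+) = (\alpha'-\e/2)_+ \precsim \beta' \oplus 1_{\nu_0} \oplus e. \]
Now apply $\phi_{m,m+1}$.
The projection $1_{\nu_0}$ becomes $1_{\nu_0L_m}$, and $\nu_0L_m \leq 3\dl_n\ell N_{m+1}$.
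The element $e$ becomes $\bigoplus_\sigma e \circ \pi_{m,\sigma}$.
By Proposition \ref{Composite}(v), at most $10\e_mL_m$ of these summands are nonzero at any point of $C_{m+1}$.
By Lemma \ref{Vandermonde}, their sum is Cuntz below a constant projection of rank at most
\[ 10\e_mL_m\ell N_m \leq 2\dl_n\ell N_{m+1}. \]
The proposition therefore holds with $m+1$ in place of $m$.
\end{proof}

\begin{prop}
\label{RCModel}
We have $\rc(C(Y) \rtimes \Z) \leq \rc(C(X) \rtimes G)$.
\end{prop}

\begin{proof}
Suppose that $A$ has $r_0$-comparison, where $r_0>0$.
Let $\gamma>0$, and put $r=r_0+4\gamma$.
It suffices to show that $B$ has $r$-comparison.
So let $a,b \in \M_\ell(B)_+$ satisfy $d_\tau(a)+r<d_\tau(b)$ for all $\tau \in \mathrm{T}(B)$, and let $\e \in (0,1)$.
We shall show that $(a-5\e)_+ \precsim b$.

Put $f(t)=\min\{1,t/\e\}$ and $g_\kappa(t)=\min\{1,(t-\kappa)_+/\kappa\}$.
Then $\tau(f(a)) \leq d_\tau(a)$, and $\tau(g_\kappa(b))$ increases to $d_\tau(b)$ as $\kappa$ decreases to $0$.
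Since $\mathrm{T}(B)$ is compact, there is $\kappa>0$ such that
\begin{equation}
\label{Gap}
\min_{\tau \in \mathrm{T}(B)} \big(\tau(g_\kappa(b))-\tau(f(a))\big) > r.
\end{equation}
The finite sums $\sum_j f_ju^j$, in which each $f_j$ is the restriction of a continuous function on $\Omega$ depending on finitely many coordinates, form a dense $*$-subalgebra of $B$.
Choose positive $\ell \times \ell$ matrices $a',b'$ over this subalgebra with $\|a-a'\|<\e$ and $\|b-b'\|<\kappa$, and so close to $a,b$ that \eqref{Gap} holds for $a',b'$.
Choose $R \in \N$ such that $a'$ and $b'$ involve only the powers $u^j$ with $|j| \leq R$, and only the coordinates $y_k(i)$ with $k \leq R$ and $|i| \leq R$.

Let $n_0 \geq R$ be such that $N_{n_0}>2R$.
Let $p \in \M_\ell(B)$ be $1_\ell$ times the characteristic function of $\bigcup_{i=R}^{N_{n_0}-1-R} T^iY_{n_0}$.
Then
\[ [1-p]=2R\ell\, q_{n_0}, \qquad \tau(1-p)=2R\ell/N_{n_0} \quad (\tau \in \mathrm{T}(B)). \]
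As $n_0 \to \infty$, the elements $pa'p$ and $pb'p$ tend to $a'$ and $b'$ in the $2$-norms of the traces, uniformly over $\mathrm{T}(B)$.
By polynomial approximation of $f$ and $g_\kappa$, we may therefore fix $n_0$ so large that \eqref{Gap} holds for $pa'p$ and $pb'p$, and that
\begin{equation}
\label{SmallEdge}
2R\ell/N_{n_0} \leq \gamma.
\end{equation}

The entries of $pa'p$ and $pb'p$ are sums of terms
\[ u^i\big((f' \circ T^i)1_{Y_{n_0}}\big)u^{-i'}, \qquad R \leq i,i'<N_{n_0}-R, \]
where $f'$ is one of the coefficient functions of $a'$ or $b'$.
On $Y_{n_0}$, the function $f' \circ T^i$ depends only on coordinates of level at most $n_0$ within the block $[0,N_{n_0})$, and so it is a continuous function of the label $y_{n_0}(0)$.
Hence $pa'p=\iota_{n_0}(\alpha_0)$ and $pb'p=\iota_{n_0}(\beta_0)$ for some $\alpha_0,\beta_0 \in \M_{\ell N_{n_0}}(C(C_{n_0}))$, which we may take to be positive.

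For $n \geq n_0$, put
\[ \alpha=\phi_{n_0,n}((\alpha_0-\e)_+), \qquad \beta=\phi_{n_0,n}((\beta_0-\kappa)_+). \]
At each point of $C_n$, the rank of $\alpha$ is at most the trace of $\phi_{n_0,n}(f(\alpha_0))$, and the rank of $\beta$ is at least the trace of $\phi_{n_0,n}(g_\kappa(\beta_0))$.
So Lemma \ref{FiniteStage}, applied to $g_\kappa(\beta_0)-f(\alpha_0)$, shows that for all large $n$,
\[ \rank \alpha(c)+rN_n < \rank \beta(c) \qquad (c \in C_n). \]
Put $\ell'=\ell+\lceil 3\gamma \rceil$, and fix such an $n$ for which, in addition,
\[ (r_0+\gamma)(1-\e_n)>r_0, \qquad \gamma N_n \geq 1, \qquad 5\dl_n\ell' \leq \gamma. \]
Choose an integer $j$ with $2\gamma N_n \leq j \leq 3\gamma N_n$.
After padding with zeros, $\alpha \oplus 1_j$ and $\beta$ lie in $\M_{\ell'N_n}(C(C_n))$, and they satisfy the hypothesis of Proposition \ref{Transfer} with $r_1=r_0+\gamma$.
Applying that proposition and then $\iota_m$, we obtain $m>n$ and $\nu \leq \gamma N_m$ such that
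\[ [(pa'p-2\e)_+] + jq_n \leq [(pb'p-\kappa)_+] + \nu q_m. \]
By \eqref{SmallEdge},
\[ jN_m/N_n \geq 2\gamma N_m \geq 2R\ell N_m/N_{n_0}+\nu, \]
and so $jq_n \geq [1-p]+\nu q_m$.
Since $B$ has stable rank one (Proposition \ref{Minimal}), the projection class $\nu q_m$ may be cancelled, leaving
\begin{equation}
\label{Cancelled}
(pa'p-2\e)_+ \oplus (1-p) \precsim (pb'p-\kappa)_+.
\end{equation}

Finally, $a' \leq 2pa'p+2(1-p)a'(1-p)$, and therefore
\[ a-5\e \leq 2(pa'p-2\e)_+ + 2\|a'\|(1-p). \]
Also $pb'p-\kappa \leq pbp$.
By \eqref{Basic} and \eqref{Cancelled}, it follows that $(a-5\e)_+ \precsim b$.
As $\e$ was arbitrary, $a \precsim b$.
\end{proof}

\section{Amenable group actions with the uniform Rokhlin property}
\label{MainSect}

We first collect what has been proved so far.
Minimality of the action is not required.

\begin{thm}
\label{Reduction}
Let a countably infinite amenable group $G$ act on a compact metrizable space $X$ with the URP.
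For every real number $\xi<\mdim(X,G)$, there is a minimal homeomorphism $T$ of an infinite compact metrizable space $Y$, with an odometer factor, such that
\[ \mdim(Y,T)>\xi \quad \text{and} \quad \rc(C(Y) \rtimes \Z) \leq \rc(C(X) \rtimes G). \]
\end{thm}

\begin{proof}
Choose $\eta>0$ with $\mdim_\eta(X,G)>\xi$, and put $D=\Widim_\eta(X,d)$.
Carry out the construction of Section \ref{ModelSect} with $N_1$ so large and $\dl_1$ so small that
\[ 1/N_1+(D+1)\dl_1 < \mdim_\eta(X,G)-\xi. \]
Now apply Propositions \ref{Minimal}, \ref{MdimModel} and \ref{RCModel}.
\end{proof}

The main theorem of \cite{OpenAI} states that, for every minimal homeomorphism $T$ of an infinite compact metrizable space $Y$,
\begin{equation}
\label{IntegerCase}
\rc(C(Y) \rtimes \Z)=\tfrac12\,\mdim(Y,T),
\end{equation}
the value $\infty$ being allowed.
We need only the inequality $\geq$, and only for extensions of odometers.

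\begin{thm}
\label{LowerBound}
Let a countably infinite amenable group $G$ act on a compact metrizable space $X$ with the URP.
Then
\[ \rc(C(X) \rtimes G) \geq \tfrac12\,\mdim(X,G). \]
\end{thm}

\begin{proof}
By Theorem \ref{Reduction} and \eqref{IntegerCase}, we have $\xi<2\,\rc(C(X) \rtimes G)$ for every real $\xi<\mdim(X,G)$.
\end{proof}

\begin{cor}
\label{Equality}
Let a countably infinite amenable group $G$ act freely and minimally on a compact metrizable space $X$, with the URP and COS.
Then
\[ \rc(C(X) \rtimes G) = \tfrac12\,\mdim(X,G) \]
in $[0,\infty]$.
In particular, this equality holds for a free minimal action if either
\begin{enumerate}
\item[(i)] $G=\Z^d$ for some $d \geq 1$; or
\item[(ii)] the action has a free action on a finite-dimensional compact metrizable space as a factor.
\end{enumerate}
\end{cor}

\begin{proof}
For free minimal actions with the URP and COS, the inequality $\leq$ is the main result of \cite{Niu:URP}.
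The inequality $\geq$ is Theorem \ref{LowerBound}.
In case (i), the URP and COS are established in \cite{Niu:Zd}.
In case (ii), the factor is almost finite by \cite[Theorem E]{GlasnerLiu}, and so it has the URP and dynamical comparison.
This pair of properties passes to extensions, and for minimal actions it implies COS \cite{Naryshkin}.
\end{proof}

\begin{remark*}
It follows that two actions as in Corollary \ref{Equality} with isomorphic crossed products have the same mean dimension, even if the acting groups are different.
\end{remark*}

Recall that an action has the \emph{small boundary property} if the topology has a basis of open sets whose boundaries are null for every invariant probability measure.

\begin{cor}
Let a countably infinite amenable group $G$ act freely and minimally on a compact metrizable space $X$, with the URP.
Consider the following statements:
\begin{enumerate}
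\item[(i)] $C(X) \rtimes G$ is $\mathcal{Z}$-stable;
\item[(ii)] $\rc(C(X) \rtimes G)=0$;
\item[(iii)] $\mdim(X,G)=0$;
\item[(iv)] the action has the small boundary property.
\end{enumerate}
Then \textup{(i)} $\Rightarrow$ \textup{(ii)} $\Rightarrow$ \textup{(iii)} $\Leftrightarrow$ \textup{(iv)}.
If the action also has COS, and in particular in the two cases listed in Corollary \ref{Equality}, then all four statements are equivalent.
\end{cor}

\begin{proof}
A simple, unital, exact, $\mathcal{Z}$-stable $\mathrm{C}^*$-algebra with a trace has strict comparison \cite{Rordam}, which gives (i) $\Rightarrow$ (ii).
The implication (ii) $\Rightarrow$ (iii) is Theorem \ref{LowerBound}.
The small boundary property always implies zero mean dimension \cite{LindenstraussWeiss}, and the converse holds for free actions with the URP \cite{Niu:Z}.
For free minimal actions with the URP and COS, (iii) $\Rightarrow$ (i) is the main theorem of \cite{Niu:Z}.
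\end{proof}

\end{document}
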